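# A nearly integrable Hamiltonian with a dense orbit on an energy surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman asked in 1998 whether a smooth Hamiltonian close to $\frac12|p|^2$ on $\mathbb T^n\times\mathbb R^n$ can have a dense orbit on an energy surface. We show that it can, for every $n\ge 6$ and with an arbitrarily $C^\infty$-small perturbation. In our examples KAM tori occupy most of the volume of the energy surface. The surface also contains an open dense invariant set in which almost every orbit is dense and has a positive Lyapunov exponent.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, $M=\mathbb T^n\times\mathbb R^n$ and $H_0(q,p)=\frac12|p|^2$. The quasi-ergodic hypothesis of the Ehrenfests and Birkhoff says that a typical Hamiltonian has a dense orbit on a typical energy surface. Near $H_0$, KAM tori fill most of the surface, but for $n\ge3$ they do not separate it. In his ICM address, Herman [He] asked for a single example: *is there a smooth $H$ close to $H_0$ whose flow has a dense orbit on $H^{-1}(1/2)$?*

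### Previous results

- Kaloshin and Saprykina [KS] constructed an orbit whose closure has maximal Hausdorff dimension.
- Kaloshin, Zhang and Zheng [KZZ] constructed, for $n=3$, an orbit accumulating on a set of KAM tori of positive measure.
- Guardia and Kaloshin [GK] obtained an orbit whose closure has almost full measure, for two and a half degrees of freedom and finite smoothness. As they point out, they do not obtain a dense orbit. To my knowledge this is the strongest previous result on Herman's question.

Transitivity is known in settings where KAM theory does not apply, such as $C^1$-generic symplectomorphisms [ABC] and certain perturbations of linear Hamiltonians [FS]. Blender constructions [NP, GP, P1, P2] give transitivity or ergodicity on normally hyperbolic laminations, which are nowhere dense.

Positive metric entropy near integrable systems was obtained in [Ch, BT, BCI], without transitivity. A Hamiltonian flow with an open dense chaotic set whose complement has positive measure was built in [CHPZ], but not as a perturbation of a nondegenerate integrable system.

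### New results

**Theorem 1.** *Let $n\ge6$, $l\ge2$ and $\varepsilon>0$. There is $H\in C^\infty(M)$ with $\|H-H_0\|_{C^l(M)}<\varepsilon$ whose energy surface $\mathcal S=H^{-1}(1/2)\cong\mathbb T^n\times S^{n-1}$ contains an open dense invariant set $\mathcal U$ with the following property. For Liouville-almost every point of $\mathcal U$, the forward and backward orbits are both dense in $\mathcal S$, and the largest Lyapunov exponent is positive.*

**Corollary 2.** *Let $n\ge6$ and $\eta>0$. Arbitrarily $C^\infty$-close to the Euclidean metric on $\mathbb T^n$ there are Finsler metrics, not necessarily reversible, whose geodesic flow is topologically transitive, has positive metric entropy, and has KAM tori filling a proportion at least $1-\eta$ of the unit sphere bundle.*

*Proof.* The surface $\mathcal S$ is fibrewise strictly convex, so it is the unit cosphere bundle of a Finsler metric close to the flat one. The geodesic flow is a smooth time change of the flow of $H$. Pesin's formula gives positive entropy. The KAM theorem [Pö], applied to the 2-homogeneous Hamiltonian of the metric, gives the tori. ∎

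The cases $n=3,4,5$ remain open. We do not prove genericity, or ergodicity on $\mathcal U$.

### Method

One step of the proof (§6) loosely follows Guardia and Paradela [GP]. Two homoclinic channels whose scattering maps differ by an *arbitrarily weak* kick can generate transitive dynamics in degenerate centre directions, because equidistribution compensates for the weakness. The kick can therefore be chosen last, as the smallest parameter of the construction.

We use infinitely many pairs of channels, on an open dense set where hyperbolicity fades towards the boundary. In the smooth category we can prescribe the scattering maps exactly, so we do not need the robustness that blenders provide in [GP].

The main new task is to build that open dense set inside a nearly integrable system.

1. We perturb $H_0$ to a system with zero Lyapunov exponents and a dense family of resonant "rooms" (§3, §4).
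2. We thread through all the rooms one connected invariant submanifold of codimension four with trivial normal dynamics (§4). This step uses $n\ge6$.
3. We put a slow Anosov flow in the normal directions and spread it over an open dense set (§5).
4. We add the kicks (§6) and conclude (§7).

Several other ideas are borrowed. Scattering maps come from [DLS], and their use as iterated function systems goes back to [Mo, NP]. Inserting a geodesic flow into a periodic region is from [BI, BCI]. That Givental's surfaces give Anosov hypersurfaces in $\mathbb R^4$ was observed in [Be]. Spreading a model over an open dense set and letting hyperbolicity fade at its boundary are from [Ka, HPT]. Proposition 8 is in the spirit of Brin's transitivity argument [Br].

**Conventions.** We use $\omega=dp\wedge dq$ and $\iota_{X_F}\omega=-dF$, and write $\phi_F^t$ for the flow of $F$. We take $\varepsilon$ small. Each perturbation below is a series of compactly supported terms that can be made arbitrarily $C^\infty$-small. We always take the $j$-th term smaller than $2^{-j}\varepsilon/10$ in $C^{l+j}$, so the sums are smooth and the total perturbation is smaller than $\varepsilon$ in $C^l$.

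## 2. Neutral Hamiltonians

A Hamiltonian $F$ with complete flow is *neutral* if $\sup\|D\phi^t_F\|\le e^{o(|t|)}$ on every compact invariant set. The exponential growth rate of this supremum equals the supremum of the top Lyapunov exponents of the ergodic measures on the set [Sc]. So $F$ is neutral exactly when every compactly supported ergodic measure has only zero exponents.

**Lemma 3.**

(a) *Let $F_1,\dots,F_k$ be commuting neutral Hamiltonians, and suppose every compact set lies in a compact set invariant under all their flows. Then every smooth function of $F_1,\dots,F_k$ is neutral.*

(b) *Let $\Sigma$ be a symplectic surface, and let $F(s,A)$ be a Hamiltonian on an open subset of $\Sigma\times\mathbb T^d\times\mathbb R^d$ that is independent of the angles. If no function $F(\cdot,A)$ has a nondegenerate saddle, then $D\phi^t_F$ grows at most polynomially along every recurrent orbit.*

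*Proof.* (a) The flow of $g(F_1,\dots,F_k)$ is $\phi_{F_1}^{t\partial_1g}\circ\dots\circ\phi_{F_k}^{t\partial_kg}$. Differentiating the times contributes only factors linear in $t$.

(b) The action $A$ is constant. The projection of the orbit to $\Sigma$ is a recurrent orbit of a Hamiltonian flow on a surface, so it is fixed or periodic. In both cases its multipliers lie on the unit circle. The full derivative is block triangular, and its other diagonal blocks are identities. ∎

## 3. Two degrees of freedom

Let $O=\{0<|p|<2\}\subset T^*\mathbb T^2$. A *tube* of a Hamiltonian $h$ is an open subset of $O$ with symplectic coordinates $(w,\tau,A)\in D\times\mathbb T\times J$ in which $h$ is a function of $A$ with positive derivative. Here $D\subset\mathbb C$ is an open round disc centred at $0$ and $J$ is an open interval.

**Proposition 4.** *There is a smooth $h$ on $T^*\mathbb T^2$, arbitrarily $C^l$-close to $\frac12|p|^2$, such that:*

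(a) *$h=\frac12|p|^2$ outside $O$, and $p\cdot\partial_ph>0$ for $p\ne0$;*

(b) *$h$ is neutral;*

(c) *there is a countable family of pairwise disjoint tubes with dense union in $O$, and each level $\{h=e\}$ with $0<e\le1$ meets infinitely many of them.*

By (a), the positive levels of $h$ are compact, regular and connected.

*Proof.* A *cell* is an open subset of $O$ with symplectic coordinates $(\theta_0,\theta_1,I_0,I_1)\in\mathbb T^2\times\Omega$ in which the Hamiltonian depends only on $I$. We describe an operation inside a cell and then iterate it.

**The operation.** Suppose that
$$\partial_{I_1}h=0,\qquad \partial^2_{I_1}h\neq0,\qquad \partial_{I_0}h\ne0 \tag{1}$$
along a compact arc $\{I_1=g(I_0):I_0\in J_0\}$, possibly a single point. Continue the arc slightly by the implicit function theorem, and put $F(I_0)=h(I_0,g(I_0))$. The Morse lemma with a parameter gives coordinates $(I_0,y)\in J_1\times(-b,b)$ near the arc in which
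$$h=F(I_0\pm\tfrac12y^2).$$
Near $\theta_1=0$ the conjugate coordinates are $\vartheta=\theta_0+\theta_1\,\partial I_1/\partial I_0$ and $x=\theta_1\,\partial I_1/\partial y$. They are defined on $|x|\le b'$ for some small $b'$.

Fix a smooth function $V$ with $V=0$ for $|x|\ge b'$, with $xV'(x)>0$ for $0<|x|<b'$, and with $V=V(0)+\frac12x^2$ near $0$. Fix cut-offs $\chi\in C_c^\infty(J_1)$ and $\chi_1\in C_c^\infty(-b,b)$ with values in $[0,1]$, equal to $1$ near $J_0$ and near $0$ respectively. For a large integer $P$ put $\nu=2\pi/P$ and
$$U=\tfrac12y^2+\nu^2\chi(I_0)\chi_1(y)V(x),\qquad \tilde h=F(I_0\pm U).$$
The difference $\tilde h-h$ has compact support in the cell and tends to $0$ in $C^\infty$ as $P\to\infty$. For large $P$ the following three properties hold.

*(i) If $h$ is neutral, so is $\tilde h$.* The function $\tilde h$ does not depend on $\theta_0$. For fixed $I_0$, the critical points of $U$ satisfy $y=0$ and $\chi V'(x)=0$. At such a point $\chi V''(x)\ge0$, so it is not a nondegenerate saddle. Lemma 3(b) applies in the cell, and nothing changes outside it.

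*(ii) There is a region filled with tubes.* Choose an open interval $J_2\supset J_0$ on which $\chi=1$, and a small $\delta>0$. The *core* is the invariant open set
$$\{I_0\in J_2,\ y^2+\nu^2x^2<\delta\}.$$
On it, the flow of $I_0\pm U$ moves $\vartheta$ at unit speed and rotates $(x,y)$ with period $P$.

Let $D$ be a small disc in the $(x,y)$-plane that is disjoint from its images at times $1,\dots,P-1$. Whenever $\{\vartheta=0,\ (x,y)\in D,\ I_0\pm U\in J\}$ lies in the core, its orbit is a tube, with $A=P(I_0\pm U)$ up to sign. Hence every nonempty invariant open subset of the core contains a tube.

Taking $J_0\subset J\Subset J_2$ and discs $D$ in disjoint annuli, we get infinitely many disjoint tubes, each meeting every level $\{\tilde h=e\}$ with $e\in F(J_0)$. Extend them to a maximal disjoint family of tubes in the core. Its union is dense in the core.

*(iii) The rest is filled with cells.* In the region $\mathbb T^2\times J_1\times(-b,b)$ the level sets of $(I_0,U)$ are compact. They are regular off the nowhere dense set $\{U=0\}\cup\{x=y=0\}$, and the core is a union of level sets. By the Arnold–Liouville theorem, the old cell therefore contains countably many cells for $\tilde h$, disjoint from each other and from the core, whose union with the core is dense in the old cell.

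**The iteration.** Start with $\frac12|p|^2$ and the cells $\mathbb T^2\times\Omega_j$, $j\ge1$, where the $\Omega_j$ are disjoint open sectors with dense union in $\{0<|p|<2\}$. In $\Omega_j$ choose a ray of rational direction. Its segment $\{1/j\le\frac12|p|^2\le1\}$ satisfies (1) in a suitable integral basis. The first time we need to work in the $j$-th sector, we begin by applying the operation to this segment.

Now run through a countable base of open subsets of $O$. If the current set meets a core, do nothing. Otherwise it contains a point $(\theta^*,I^*)$ of a cell. After a small compactly supported change of $h(I)$ and an integral change of basis, (1) holds at $I^*$. Translate the angles so that $\theta_1^*=0$ and apply the operation at $I^*$. The new core contains the chosen point.

Cores are never modified once they are created, so the limit $h$ satisfies (c). It satisfies (a) if the perturbations are small enough. The Hamiltonian $h_k$ obtained after step $k$ is neutral, so there is $T_k>0$ with
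$$\sup_{|p|\le2}\|D\phi_{h_k}^{\pm T_k}\|<e^{T_k/k}.$$
Choose the later perturbations so small that this inequality also holds for $h$. Submultiplicativity gives (b). ∎

From now on, "tube" means a member of the family in (c).

## 4. A connected submanifold through all the rooms

Write $M=(T^*\mathbb T^2)^3\times T^*\mathbb T^{n-6}$, with points $(z_1,z_2,z_3,q',p')$. Put
$$H_1=h(z_1)+h(z_2)+h(z_3)+\tfrac12|p'|^2,\qquad \mathbf e=(h(z_1),h(z_2),h(z_3),p'),$$
$$\mathcal S_1=H_1^{-1}(1/2),\qquad M^*=\{H_1<1,\ h(z_i)>0\text{ for all }i\}.$$
By Lemma 3(a), every smooth function of $\mathbf e$ is neutral.

**Rooms.** Three tubes $T_1,T_2,T_3$ define a *room*
$$R=\{z_i\in T_i\text{ for all }i\}\cap M^*\cong\Delta\times\mathbb T^d\times\Omega,\qquad d=n-3.$$
Here $\Delta\subset\mathbb C^3$ is a polydisc with coordinates $(w_1,w_2,w_3)$. In the room, $\mathbf e$ depends only on the actions $A=(A_1,A_2,A_3,p')\in\Omega$.

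The rooms are pairwise disjoint. Their union meets $\mathcal S_1$ in a dense set, because $\mathcal S_1\cap M^*$ is dense in $\mathcal S_1$ and projects submersively to each of the three factors.

**Corridors.** Indices are taken modulo 3. Two tubes $T_{i+1},T_{i+2}$, with disc radii $r_{i+1},r_{i+2}$, define a *corridor of type $i$*:
$$C=\{z_{i+1}\in T_{i+1},\ w_{i+1}=r_{i+1}/2,\ \ z_{i+2}\in T_{i+2},\ w_{i+2}=-r_{i+2}/2\}\cap M^*.$$
The variable $z_i$ is unrestricted, so a corridor crosses the separatrices and invariant tori of the $i$-th factor. It is a symplectic submanifold of codimension four, invariant under the flows of all components of $\mathbf e$.

The *sleeve* of $C$ is the open set obtained by letting $w_{i+1}$ and $w_{i+2}$ move by less than a quarter of the respective radius. Distinct corridors have disjoint sleeves. For equal types this holds because tubes are disjoint. For types $i$ and $i+1$, the coordinate $w_{i+2}$ is near $-r_{i+2}/2$ in one sleeve and near $r_{i+2}/2$ in the other.

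We keep only the rooms and corridors that meet $\mathcal S_1$. Each room then meets exactly three corridors. It meets each of them in a set $L\times\mathbb T^d\times\Omega$, where $L\subset\Delta$ is a disc.

**Lemma 5.** *The corridors can be listed without repetition as $C_1,C_2,\dots$ so that consecutive ones meet a common room.*

*Proof.* Call two corridors adjacent if they meet a common room. We show that this graph stays connected when any finite set of vertices is deleted. Call a tube *new* if no deleted corridor uses it.

The set $\mathcal E=\mathbf e(\mathcal S_1\cap M^*)$ is connected, and each set $\mathbf e(C\cap\mathcal S_1)$ is open in it. Fix $e\in\mathcal E$. By Proposition 4(c) there are new tubes $T_1',T_2',T_3'$ meeting the levels $e_1,e_2,e_3$.

Any remaining corridor on which $\mathbf e$ takes the value $e$ is joined, through remaining corridors, to the corridors of the room $(T_1',T_2',T_3')$. For type 1, a path is
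$$(\ast,T_2,T_3)\sim(T_1',\ast,T_3)\sim(T_1',T_2',\ast),$$
and the other types are symmetric. So all these corridors lie in one component. That component depends on $e$ in a locally constant way, and hence is the only one.

Now build the list inductively. Given $C_1,\dots,C_k$, delete $C_1,\dots,C_{k-1}$. Then join $C_k$ by a simple path to the first unlisted corridor in some fixed enumeration. ∎

**Proposition 6.** *There exist an embedded $H_1$-invariant symplectic submanifold $N\subset M^*$ of codimension four, a smooth function $f:N\to(0,1]$, and a symplectic embedding $\Phi$ of a neighbourhood of $\{0\}\times N\subset\mathbb C^2\times N$ into $M$, with the following properties.*

(a) *$\Phi(0,c)=c$ and $H_1(\Phi(w,c))=H_1(c)$.*

(b) *$H_1|_N$ has no critical points, and $N_0=N\cap\mathcal S_1$ is connected.*

(c) *The sets $\{f\ge t\}$, $t>0$, are compact. The Hamiltonians $f$ and $H_1|_N$ commute and are neutral.*

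(d) *For every room $R$, the set $N\cap R$ and the restriction of $f$ to it are $\mathbb T^d$-invariant, and $A$ takes every value of $\Omega$ on $N\cap R$. Moreover, $\Phi(w,c)\in R$ if and only if $c\in R$. In that case $\Phi$ changes only the $\Delta$-coordinate of $c$, independently of the angles.*

*Proof.* **Step 1: bands.** For each $j$ we join $C_j$ to $C_{j+1}$ inside a common room $\Delta\times\mathbb T^d\times\Omega$, where they correspond to discs $L$ and $L'$. A room meets only three corridors, so it is used at most twice, and then for consecutive values of $j$.

Let $\pi,\pi':\mathbb C\times\mathbb C^2\to\mathbb C^3$ be cyclic permutations of the coordinates followed by translations, such that $L\subset\pi(\mathbb C\times0)$ and $L'\subset\pi'(\mathbb C\times0)$. Write $s=x+iy$ for the first variable. The translations along $L$ and $L'$ are free. Choose them, and a small $\lambda>0$, so that
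$$Q=\pi\big(([0,2\lambda]\times[-\lambda,\lambda])\times0\big)\subset L,\qquad Q'=\pi'\big(([1-2\lambda,1]\times[-\lambda,\lambda])\times0\big)\subset L'.$$
If the preceding step used the same room, keep these squares away from its squares and its strip.

Choose an embedded arc $[0,1]\to\Delta$ equal to $x\mapsto\pi(x,0)$ near $0$ and to $x\mapsto\pi'(x,0)$ near $1$. For $0<x<1$ we require it to avoid the closures of $L\setminus Q$, of $L'\setminus Q'$, of the third corridor's sleeve, and of any preceding strip. This is possible because the complement of the closed sleeve in $\Delta$ is connected and the other obstacles have codimension four.

The arc extends to a symplectic embedding $\Psi$ of a neighbourhood of $[0,1]\times0\subset\mathbb C\times\mathbb C^2$, equal to $\pi$ and $\pi'$ near the two ends. To see this, take a symplectic frame along the arc whose first vector is the velocity and which agrees with the given frames near the ends. It exists because the stabiliser of a vector in $Sp(6,\mathbb R)$ is connected. Extend the arc affinely along this frame. Moser's argument makes the resulting map symplectic without changing it on the segment or near its ends.

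Take $\eta\in(0,\lambda)$ so small that the closure of the strip $\Psi(([0,1]\times(-\eta,\eta))\times0)$ keeps the avoidance properties for $0<x<1$. Choose an open ball $B\Subset\Omega$ containing an action value at which $H_1=1/2$. Remove from the two corridors the closed *holes*
$$Q\times\mathbb T^d\times\overline B,\qquad Q'\times\mathbb T^d\times\overline B,$$
and add the *band* $(\text{strip})\times\mathbb T^d\times B$.

Let $N$ be the result of doing this for all $j$. A sleeve meets only its own corridor and the bands attached to that corridor. A room meets only three corridors and at most two bands. Hence $N$ is an embedded symplectic submanifold. It is invariant under the flows of the components of $\mathbf e$, and $H_1|_N$ has no critical points.

**Step 2: the map $\Phi$.** On a corridor of type $i$, let $\Phi(w,\cdot)$ translate $(w_{i+1},w_{i+2})$ by $w$. On a band, let it send $(\Psi(s,0),\tau,A)$ to $(\Psi(s,w),\tau,A)$. These formulas agree near the ends of the bands and define a symplectic local diffeomorphism near $\{0\}\times N$. Since $N$ is embedded, it is injective on a smaller neighbourhood. This gives (a) and the statements about $N$ and $\Phi$ in (d).

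**Step 3: connectedness.** Consider a corridor $C$, say of type 1. The set $\mathbf e(C\cap\mathcal S_1)$ is parametrised by a convex set of values of $(e_2,e_3,p')$. The map $\mathbf e|_C$ is a submersion, and its fibres $\{h=e_1\}\times(\text{torus})$ are connected.

A hole removes from a fibre either nothing or a set (closed square)$\times$(torus) lying inside (open disc)$\times$(torus). So the fibres remain nonempty and connected, and what is left of $C\cap\mathcal S_1$ is connected. The bands join consecutive corridors inside $\mathcal S_1$. This proves (b).

**Step 4: the function $f$.** The map $\mathbf e:C_j\to\mathbf e(C_j)$ is proper, with bounded open image. Let $f_j$ be a smooth function of $\mathbf e$ on $C_j$, with values in $(0,1/j]$, tending to $0$ at the boundary of that image. Away from the holes, put $f=f_j$.

For the hole with square $Q$, choose smooth functions with values in $[0,1]$ as follows:

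- $a(x)$ equals $1$ exactly on $[0,2\lambda]$ and is monotone on each side of this interval;
- $b(y,A)$ equals $1$ exactly on $[-\lambda,\lambda]\times\overline B$;
- $v(y,A)$ is positive exactly on $(-\eta,\eta)\times B$.

Take $a$ and $b$ supported close to the sets where they equal $1$. On the remaining part of $C_j$ near the hole, put
$$f=f_j\,\big(1-a(x)(b-v)\big)\quad(x<\lambda),\qquad f=f_j\,\big(1-a(x)b\big)\quad(x\ge\lambda).$$
The two formulas agree near every remaining point with $x=\lambda$, because $v$ vanishes near such a point. Use the mirror-image formulas at $Q'$. On the band put
$$f=\big((1-\varsigma(x))f_j+\varsigma(x)f_{j+1}\big)\,v,$$
where $\varsigma$ is smooth and monotone, equal to $0$ near $0$ and to $1$ near $1$.

Then $f$ is smooth and positive on $N$, is torus-invariant in every room, and commutes with $\mathbf e$. It tends to zero at the boundary of each $\mathbf e(C_j)$, at limit points in the holes or band closures that do not belong to $N$, and as $j\to\infty$. So the sets $\{f\ge t\}$ are compact.

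The Hamiltonian $H_1|_N$ is neutral by restriction. For $f$, note that $N\cap R$ is invariant for each room $R$. An ergodic measure carried outside the rooms that contain bands sees only a function $f_j$ of $\mathbf e$, so its exponents vanish.

In a room containing a band, fix $A$. Near every point, $f$ is either constant or weakly monotone in $x$. At a critical point, $\partial_xf$ therefore has a local extremum, so $\partial_x^2f=\partial_y\partial_xf=0$. Thus there are no nondegenerate saddles, and Lemma 3(b) applies. This proves (c). ∎

## 5. A slow geodesic flow on an open dense set

### 5.1. The model

By Givental's theorem [Gi], the closed nonorientable surface $S$ of Euler characteristic $-4$ has a Lagrangian embedding in $\mathbb C^2$. Give it a hyperbolic metric, so that $S=\Gamma\backslash\mathbb H^2$. Weinstein's neighbourhood theorem and a rescaling give a symplectic embedding $\iota$ of the closed unit disc bundle of $T^*S$ into $\mathbb C^2$.

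Let $\lambda_0$ be the radial primitive of the symplectic form on $\mathbb C^2$, and let $\lambda_{\rm can}$ be the tautological form. On the unit disc bundle of $\mathbb H^2$ we can write
$$\iota^*\lambda_0=\lambda_{\rm can}+d\Lambda,\qquad \Lambda\circ\gamma=\Lambda+\theta(\gamma)\quad(\gamma\in\Gamma),$$
where $\theta:\Gamma\to\mathbb R$ is a homomorphism.

By Proposition 6(c), there is a smooth positive function $r_0$ such that, with $r=r_0\circ f$, all points $(\sqrt{r(c)}\,\iota(\cdot),c)$ lie in the domain of $\Phi$. Let $\xi^t$ be the Hamiltonian flow of $r$ on $N$. Define the symplectic manifold
$$\mathcal Y=\Gamma\backslash\{(\zeta,c)\in T^*\mathbb H^2\times N:\ |\zeta|<r(c)\},\qquad \gamma(\zeta,c)=(\gamma\zeta,\xi^{\theta(\gamma)}c).$$
The functions $|\zeta|$, $H_1(c)$ and $f(c)$ descend to $\mathcal Y$.

**Proposition 7.** *There is a symplectic open embedding $\Theta:\mathcal Y\to M$ with $H_1\circ\Theta=H_1(c)$ whose image contains a dense subset of $\mathcal S_1$.*

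*Proof.* Put $u=\Lambda(\zeta/r(c))$ and
$$\Xi(\zeta,c)=\big(\sqrt{r(c)}\;\iota(\zeta/r(c)),\ \xi^{-u}c\big).$$
The first component pulls $\lambda_0$ back to $\lambda_{\rm can}+r\,du$. The second pulls $\omega_N$ back to $\omega_N-dr\wedge du$. Hence $\Xi$ is symplectic. It is $\Gamma$-invariant, and it is injective on $\mathcal Y$ because $\xi^t$ preserves $r$.

So $\Theta_0=\Phi\circ\Xi$ is a symplectic open embedding with $H_1\circ\Theta_0=H_1(c)$. By Proposition 6(d), its image meets each room in a torus-invariant set on which $A$ takes every value. These properties survive composition with any Hamiltonian diffeomorphism generated by a compactly supported, angle-independent function on a room.

Let $(z_k)$ be a dense sequence in $\mathcal S_1$ consisting of points of rooms. We construct embeddings $\Theta_k$ and increasing compact sets $K_k\subset\mathcal Y$, whose interiors cover $\mathcal Y$, such that
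$$\Theta_k=\Theta_{k-1}\text{ on }K_{k-1},\qquad z_k\in\Theta_k(K_k).$$

Write $z_k=(w^*,\tau^*,A^*)\in\Delta\times\mathbb T^d\times\Omega$, and consider the tori $\{w\}\times\mathbb T^d\times\{A^*\}$. Let $O'\subset\Delta$ be the nonempty open set of $w$ whose torus lies in $\Theta_{k-1}(\mathcal Y)$. Let $K'\subset O'$ be the set of $w$ whose torus meets $\Theta_{k-1}(K_{k-1})$. It is closed in $\Delta$.

If $w^*\in O'$, keep the embedding. Otherwise consider the component of $\Delta\setminus K'$ containing $w^*$. It meets $O'$, because it either equals $\Delta$ or has a boundary point in $K'$. Choose a Hamiltonian with compact support in this component whose time-one map takes a point of $O'$ to $w^*$. Multiply it by a cut-off in $A$, equal to $1$ at $A^*$, so that its support misses $\Theta_{k-1}(K_{k-1})$. Compose $\Theta_{k-1}$ with the time-one map of the product to get $\Theta_k$. In either case, take $K_k$ large enough.

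The sequence $\Theta_k$ is locally eventually constant, and its limit is the required embedding. ∎

From now on we identify $\mathcal Y$ with its image in $M$.

### 5.2. Switching on the geodesic flow

Choose smooth nondecreasing functions $\beta_j$ on $[0,1]$, equal to $-1$ near $0$ and to $0$ near $1$, such that at each point of $(0,1)$ we have $\beta_j'>0$ for all large $j$. Choose smooth $\chi_j\ge0$ vanishing near $0$ and positive on $[1/j,\infty)$. For small $\kappa_j>0$ put
$$k(t,f)=\sum_j\kappa_j\,\beta_j\big(t/r_0(f)\big)\,\chi_j(f).$$
Each term of $k(|\zeta|,f(c))$ is smooth and has compact support in $\mathcal Y$. If the $\kappa_j$ are small enough, the sum therefore extends by zero to a smooth small function on $M$. We may also arrange that $k$ is smooth and that $0<\partial_tk\le1$ for $0<t<r_0(f)$ and $f\le 1$. Put
$$H_2=H_1+k(|\zeta|,f),\qquad \delta(c)=-k(0,f(c)),$$
$$\mathcal C=\{c\in N:\ \tfrac12<H_1(c)<\tfrac12+\delta(c)\}.$$
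In $\mathcal Y\setminus\{\zeta=0\}$, the equation $H_2=\frac12$ is equivalent to
$$c\in\mathcal C,\qquad |\zeta|=\rho(c),$$
where $\rho$ is a smooth function of $(H_1,f)$ with $0<\rho<r$.

*If the $\kappa_j$ are small enough, then $\mathcal C$ is connected.* Indeed, choose a vector field $W$ on $N$ with $dH_1(W)=1$. Let $N'$ be the open union of its trajectories through $N_0$. Each term of $\delta$ has compact support, so we can arrange that $|d\delta(W)|<1$ on $N$ and that $\delta<|H_1-\frac12|$ on $N\setminus N'$. Then $\mathcal C\subset N'$. Both $H_1$ and $H_1-\delta$ increase along $W$, so each trajectory through $N_0$ meets $\mathcal C$ in a nonempty interval. Thus $\mathcal C$ maps openly, with connected fibres, onto the connected set $N_0$.

Fix the $\kappa_j$. The map $\mu=(H_1,f)$ is proper from $\mathcal C$ to the planar open set
$$\{(a,b):\ b>0,\ \tfrac12<a<\tfrac12-k(0,b)\}.$$
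Let $\psi^t$ be the flow of $-\rho$ on $\mathcal C$. The flows $\psi^t$ and $\xi^t$ commute and preserve $\mu$. By Lemma 3(a), their derivatives grow subexponentially on compact sets.

## 6. Weak kicks

### 6.1. The flows

Identify the unit cotangent bundle of $\mathbb H^2$ with $\mathcal X=PSL_2(\mathbb R)$. Orientation-preserving isometries act by left multiplication. The geodesic flow, the stable horocycles and the unstable horocycles are given by right multiplication by
$$a(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad n^+(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad n^-(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix}.$$
Put $\mathcal U=\Gamma\backslash(\mathcal X\times\mathcal C)$ and write its points as $[x,c]$. It fibres over the compact manifold $\Gamma\backslash\mathcal X$, and $\mu$ is proper on it.

Let $G$ be a smooth function on $\mathcal U$ with $0<\rho-G<r$. We identify $\mathcal U$ with the hypersurface
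$$|\zeta|-\rho(c)+G(\zeta/|\zeta|,c)=0 \tag{2}$$
in $\mathcal Y$, and write $\varphi_G^t$ for the Hamiltonian flow of the left side of (2) on it. Thus
$$\varphi_0^t[x,c]=[xa(t),\psi^tc].$$
For general $G$ we have
$$\dot c=X_{-\rho}+X_{G(x,\cdot)}. \tag{3}$$
Where $d_xG$ vanishes on both horocyclic directions, $\dot x$ is the geodesic vector field. Indeed, at such a point $d_\zeta G$ is a multiple of $\lambda_{\rm can}$, whose symplectic dual is radial.

### 6.2. Pairs of channels with the same scattering map

Let $\gamma_1\in\Gamma$ represent a two-sided simple closed geodesic. Let $\gamma_2\in\Gamma$ preserve orientation and have an axis crossing that of $\gamma_1$. Conjugate $\Gamma$ so that $\gamma_1=a(\ell)$ with $\ell>0$ and the axes cross at $i$.

Both matrices are then symmetric. After replacing $\gamma_2$ by its inverse if necessary, we may take its entries to be positive. As noncommuting elements of an orientable closed surface group, $\gamma_1$ and $\gamma_2$ freely generate a free group. The stabiliser in $\Gamma$ of each of the boundary points $0$ and $\infty$ is $\langle\gamma_1\rangle$.

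The closed orbit $\mathfrak o=\Gamma a(\mathbb R)$ is hyperbolic. Fix $\delta_0>0$ so small that its compact neighbourhood
$$\mathcal N=\{\Gamma a(t)n^+(s)n^-(u):\ t\in\mathbb R,\ |s|,|u|\le\delta_0\}$$
contains no other complete orbit.

For $j\ge1$ consider the following element of $\Gamma$ and its transpose, which is the reversed word:
$$g_j=\gamma_1^m\,\gamma_2\gamma_1\gamma_2^{j+1}\,\gamma_1^m,\qquad g_j^{\mathsf T}=\gamma_1^m\,\gamma_2^{j+1}\gamma_1\gamma_2\,\gamma_1^m.$$
Their entries are positive, so we can factor them as
$$g_j=n^-(u_j)a(\tau_j)n^+(s_j),\qquad g_j^{\mathsf T}=n^-(s_j)a(\tau_j)n^+(u_j).$$
Take $m=m(j)$ so large that $0<u_j,s_j<\delta_0$. Since $\theta(g_j)=\theta(g_j^{\mathsf T})$, the *same* map $\sigma_j=\xi^{-\theta(g_j)}\psi^{\tau_j}$ appears in both identities
$$\varphi_0^{\tau_j}[n^-(u_j),c]=[n^+(-s_j),\sigma_jc],\qquad \varphi_0^{\tau_j}[n^-(s_j),c]=[n^+(-u_j),\sigma_jc]. \tag{4}$$

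The orbits
$$\mathfrak h_j=\Gamma n^-(u_j)a(\mathbb R),\qquad \mathfrak h_j'=\Gamma n^-(s_j)a(\mathbb R)$$
are homoclinic to $\mathfrak o$ and lie in $\mathcal N$ at times outside $(0,\tau_j)$. They are pairwise distinct, and distinct from $\mathfrak o$. To see this, note that the orbit associated with $g$ is the projection of the geodesic from $0$ to $g\infty$. It therefore determines the double coset $\langle\gamma_1\rangle g\langle\gamma_1\rangle$. Our double cosets are distinct and nontrivial in the free group.

### 6.3. Cones

There is a $\varphi_0$-invariant splitting $T\mathcal U=E^u\oplus E^s\oplus E^0$. The line bundles $E^u$ and $E^s$ are the horocyclic directions, and $E^0$ is spanned by the geodesic direction and $T\mathcal C$. Give $E^u$ and $E^s$ the horocyclic length, which $D\varphi_0^t$ multiplies by $e^{t}$ and $e^{-t}$.

On $E^0$ the growth of $D\varphi_0^t$ is subexponential, uniformly on compact sets. Indeed, if we keep $x$ in a compact fundamental domain, the flow acts on $c$ by $\xi^{t'}\psi^t$ with $|t'|\le\mathrm{const}\,(1+|t|)$. Starting from any Riemannian norm, the formula
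$$\|v\|^2=\int_{\mathbb R}e^{-|t|/2}\,|D\varphi_0^tv|^2\,dt$$
therefore defines a continuous norm on $E^0$ with $\|D\varphi_0^tv\|\le e^{|t|/4}\|v\|$.

For a positive continuous function $\alpha$ of $\mu$, define
$$\mathcal K^u=\{\|v^0\|+\|v^s\|\le\alpha\|v^u\|\},\qquad \mathcal K^s=\{\|v^0\|+\|v^u\|\le\alpha\|v^s\|\}.$$
A *$u$-curve* is a regular $C^1$ curve tangent to $\mathcal K^u$. We measure its length, and its radius about a point, using $\|v^u\|$. Define *$s$-curves* symmetrically. Put
$$W^s=\{[a(t)n^+(s),c]:\ t\in\mathbb R,\ |s|<\delta_0,\ c\in\mathcal C\}.$$
This is a hypersurface transverse to $E^u$.

**(P1)** *There are $R_0>0$ and $\alpha$ such that every $u$-curve of radius $R_0$ meets $W^s$.*

Every horocycle is dense in $\Gamma\backslash\mathcal X$ [Hed]. By compactness, there is $R_0$ such that every unstable horocyclic segment of radius $R_0$ crosses $W^s$ at an interior point. As $\alpha\to0$, the $u$-curves of radius $R_0$ centred in a given compact set become uniformly close to horocyclic segments, so they also cross $W^s$. The map $\mu$ is proper and constant on horocycles. So (P1) only requires positive upper bounds for $\alpha$ on a locally finite family of compact sets. Fix such an $\alpha$.

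**(P2)** *If $G$ is small enough in the strong (Whitney) $C^2$ topology, then $\varphi_G$ is complete. For $t\ge1$, the map $D\varphi_G^t$ sends $\mathcal K^u\setminus0$ into the interior of $\mathcal K^u$ and multiplies $\|v^u\|$ by at least $2^{\lfloor t\rfloor}$ on this cone. The same holds for $D\varphi_G^{-t}$ and $\mathcal K^s$.*

For $G=0$ the aperture shrinks by a factor $e^{-3t/4}$ and the expansion is $e^t$. Existence of the flow for $|t|\le2$, and the strict inequalities for $1\le t\le2$, are open conditions over each compact set of initial points. These conditions are locally finite because $\mu$ is proper and $\varphi_0$-invariant. Composition gives the statement for all $t\ge1$.

### 6.4. The kicks

Choose nonzero functions $F_j\in C_c^\infty(\mathcal C)$ with locally finite supports, such that $F_{2j-1}=F_{2j}$ and the fields $X_{F_j}$ span $T_c\mathcal C$ at every point $c$. The compact sets
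$$\mathcal C_j=\mu^{-1}\big(\mu(\operatorname{supp}F_j)\big)$$
form a locally finite family. Each $\mathcal C_j$ is invariant under $\psi^t$, $\xi^t$ and $\phi^t_{F_j}$. Call $i$ a *neighbour* of $j$ if $\mathcal C_i\cap\mathcal C_j\ne\emptyset$. Each index has finitely many neighbours.

Choose $t_j\in(0,\tau_j)$ such that $\Gamma n^-(u_j)a(t_j)\notin\mathcal N$. The homoclinic orbits are distinct and accumulate only on $\mathfrak o$. So these points have small closed neighbourhoods $B_j\subset\Gamma\backslash\mathcal X$ such that:

- $B_j$ is disjoint from $\mathcal N$ and meets $\mathfrak h_j$ in a single segment;
- $B_j$ is disjoint from $\mathfrak h_i'$ for every neighbour $i$ of $j$, including $i=j$;
- $B_j$ is disjoint from $\mathfrak h_i$ and from $B_i$ for every neighbour $i\ne j$.

In the local coordinates $x=n^-(u_j)a(t)n^+(s)n^-(u)$, put
$$G_j(x,c)=\chi(t)\,\chi_1(s,u)\,F_j(\psi^{-t}c).$$
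Here $\int\chi=1$, $\chi_1=1$ near $0$, and the cut-offs are supported so close to $t_j$ and to $0$ that $G_j$ defines a function on $\mathcal U$ supported over $B_j$. The supports of the $G_j$ are compact, pairwise disjoint and locally finite. Let
$$G=\sum_j\varepsilon_jG_j,\qquad \varepsilon_j>0,\qquad \varepsilon_{2j-1}/\varepsilon_{2j}\notin\mathbb Q,$$
with the $\varepsilon_j$ small enough for (P2). No lower bound on them is ever needed. Write $\varphi=\varphi_G$.

Let $c\in\mathcal C_j$. The second orbit in (4) avoids the support of $G$. Along $\mathfrak h_j$ the horocyclic derivatives of $G_j$ vanish, so by (3) the curve
$$x(t)=n^-(u_j)a(t),\qquad c(t)=\psi^t\,\phi_{F_j}^{\varepsilon_j\int_0^t\chi}(c)$$
is an orbit of $\varphi$. It meets the support of no other $G_i$. Thus, for $c\in\mathcal C_j$,
$$\varphi^{\tau_j}[n^-(u_j),c]=[n^+(-s_j),\ \sigma_j\phi_{F_j}^{\varepsilon_j}c],\qquad \varphi^{\tau_j}[n^-(s_j),c]=[n^+(-u_j),\ \sigma_jc]. \tag{5}$$
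The two scattering maps differ by exactly the weak kick $\phi^{\varepsilon_j}_{F_j}$.

### 6.5. Closed invariant sets

**Proposition 8.** *Let $Y\subset\mathcal U$ be nonempty, closed and $\varphi$-invariant. Suppose the centres of the $u$-curves of radius $R_0$ contained in $Y$ are dense in $Y$, and that the same holds for $s$-curves. Then $Y=\mathcal U$.*

*Proof.* **Step 1.** *If $Y$ contains one point of the segment $\{[n^-(u),c]:|u|<\delta_0\}$, it contains the whole segment. The same holds for $n^+$.*

Let $z\in Y$ lie in the segment, and let $\Sigma$ be a compact subsegment containing $z$. The backward images $\varphi_0^{-t}\Sigma$ lie over a compact subset of the interior of $\mathcal N$, where $\varphi$ and $\varphi_0$ have the same vector field.

For each $k$, choose a $u$-curve in $Y$ of radius $R_0$ whose centre is so close to $\varphi_0^{-k}z$ that the two $\varphi_0$-orbits stay $1/k$-close during $[0,k]$. Let $\Sigma_k$ be its subcurve with the same lengths on either side of the centre as $\varphi_0^{-k}\Sigma$ has on either side of $\varphi_0^{-k}z$. For large $k$, all these curves lie in one compact $\varphi_0$-invariant set.

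For $0\le t\le k$, the curve $\varphi_0^t\Sigma_k$ has length $O(e^{t-k})$ and slope $O(e^{-3t/4})$ relative to $E^u$. The integral of the transverse part of its velocity is therefore $O(e^{-3k/4})$. By Gronwall's inequality, its distance to $\varphi_0^{t-k}\Sigma$ tends to zero as $k\to\infty$, uniformly in $t$.

So for large $k$ these curves stay over $\mathcal N$. Hence $\varphi_0^k\Sigma_k=\varphi^k\Sigma_k\subset Y$, and in the limit $\Sigma\subset Y$. The proof for $n^+$ is the same, with time reversed and with $s$-curves.

**Step 2.** Let $Z=\{c\in\mathcal C:[1,c]\in Y\}$, a closed set. By (P1), $Y$ meets $W^s$. Every point of $W^s$ flows to a point $[n^+(s),c]$ with $|s|<\delta_0$. By Step 1, $Z$ is nonempty.

For $c\in\mathcal C_j$, Step 1 and the two identities (5) give
$$c\in Z\iff\sigma_j\phi_{F_j}^{\varepsilon_j}c\in Z\iff\phi_{F_j}^{\varepsilon_j}c\in Z.$$
Outside $\mathcal C_j$ the kick is the identity. So $Z$ is invariant under $\phi_{F_{2j}}^t$ for all $t$ in the dense subgroup $\mathbb Z\varepsilon_{2j-1}+\mathbb Z\varepsilon_{2j}$ of $\mathbb R$. Being closed, it is invariant for all real $t$.

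The fields $X_{F_j}$ span every tangent space, so $Z$ is open by the inverse function theorem. Since $\mathcal C$ is connected, $Z=\mathcal C$.

**Step 3.** By Step 1 and invariance, $Y\supset W^s$. Every nonempty open subset of $\mathcal U$ contains a $u$-curve. By (P2) and (P1), a forward image of that curve meets $W^s$. So $Y$ is dense, and $Y=\mathcal U$. ∎

## 7. Proof of Theorem 1

### The Hamiltonian

Choose $\varsigma_j\in C_c^\infty(0,1)$ equal to $1$ near the values taken by $\rho/r$ on $\mathcal C_j$. The functions
$$\hat G_j(\zeta,c)=\varsigma_j\big(|\zeta|/r(c)\big)\,G_j(\zeta/|\zeta|,c),$$
extended by zero, have pairwise disjoint compact supports in $\mathcal Y$. Put $\hat G=\sum_j\varepsilon_j\hat G_j$ and
$$H=H_1+k\big(|\zeta|+\hat G,\ f\big)\ \text{ on }\mathcal Y,\qquad H=H_1\ \text{ off }\mathcal Y.$$
Then $H-H_2$ is a sum of compactly supported terms, and the $j$-th term tends to $0$ in $C^\infty(M)$ as $\varepsilon_j\to0$. For small enough $\varepsilon_j$, the function $H$ is therefore smooth and $\|H-H_0\|_{C^l}<\varepsilon$.

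We may also assume that $|\zeta|+\hat G$ is an increasing diffeomorphism of $[0,r)$ along each ray, and that $\hat G=G$ near the hypersurface (2). Then $(\mathcal S\cap\mathcal Y)\setminus\{\zeta=0\}$ is exactly the hypersurface (2), which we have identified with $\mathcal U$.

On $\mathcal U$, the field $X_H$ is the generator of $\varphi$ multiplied by $\partial_tk(\rho,f)\in(0,1]$. Hence $\mathcal U$ is invariant under $\phi_H^t$, and the two flows have the same orbits there.

The set $\mathcal U$ is open in $\mathcal S$. To see that it is dense, suppose a nonempty open subset of $\mathcal S$ is disjoint from $\mathcal Y$. It then lies in the hypersurface $\mathcal S_1$ and is open there, which contradicts Proposition 7. The remaining set $\{\zeta=0\}$ has codimension two in $\mathcal Y$, so it has empty interior in $\mathcal S$.

### Positive exponents

Let $m$ be the Liouville measure on the compact manifold $\mathcal S$. For $z\in\mathcal U$ write $\phi_H^tz=\varphi^{T(t,z)}z$. For almost every $z\in\mathcal U$:

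- $z$ is forward and backward recurrent, by Poincaré's theorem;
- $z$ is Lyapunov regular, by Oseledets' theorem;
- $T(t,z)/t$ has a positive limit as $t\to\pm\infty$, by Birkhoff's theorem.

By (P2), the nested intersection $\bigcap_{k\ge0}D\varphi^k\,\mathcal K^u(\varphi^{-k}z)$ contains a nonzero vector $v(z)$. This vector lies in the interior of $\mathcal K^u(z)$. Its backward images stay in $\mathcal K^u$, and their $E^u$-components decay exponentially.

The derivatives of the two flows agree modulo $X_H$. At the times when the backward orbit returns to a fixed compact neighbourhood of $z$ in $\mathcal U$, our norms are comparable to a Riemannian norm on $\mathcal S$. So the class of $v(z)$ modulo $X_H$ is exponentially contracted by $D\phi_H^{-t}$ along these times. By regularity, $z$ has a positive Lyapunov exponent, and
$$v(z)\in E^+(z)\oplus\mathbb RX_H(z), \tag{6}$$
where $E^+(z)$ is the sum of the Oseledets spaces with positive exponents.

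### Dense orbits

We use two standard facts of Pesin theory for smooth volume-preserving flows on compact manifolds [BP].

- Almost every $z$ has a local unstable manifold $V(z)$, tangent to $E^+(z)$, whose points are backward asymptotic to $z$.
- By absolute continuity, a set of full measure has full leaf volume in $V(z)$ for almost every $z$.

Fix a nonempty open set $B\subset\mathcal U$, and let $Y_0\subset\mathcal U$ be the set of points whose orbit avoids $B$. Suppose that $m(Y_0)>0$. Let $\overline Y$ be the support in $\mathcal S$ of $m|_{Y_0}$, and let $Y=\overline Y\cap\mathcal U$. Then $Y$ is nonempty, closed in $\mathcal U$, invariant and disjoint from $B$.

For almost every $z\in Y$, backward recurrent points are dense in $V(z)$. Each of them is backward asymptotic to the closed invariant set $\overline Y$, and so belongs to it. Thus $\overline Y$ contains $V(z)$ together with its flow saturation.

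By (6), $Y$ then contains a $C^1$ curve through $z$ tangent to $v(z)$. A short piece of this curve is a $u$-curve. By (P2), its forward images are $u$-curves in $Y$ whose radius about $\varphi^tz$ tends to infinity. Since $z$ is forward recurrent, it is a limit of centres of $u$-curves of radius $R_0$ contained in $Y$.

Such points $z$ are dense in $Y$, by the definition of the support. Reversing time gives the same statement for $s$-curves. Proposition 8 now gives $Y=\mathcal U$, which contradicts $Y\cap B=\emptyset$.

Hence $m(Y_0)=0$. Letting $B$ run through a countable base, we find that almost every orbit in $\mathcal U$ is dense in $\mathcal U$, and therefore in $\mathcal S$. For a point that is forward and backward recurrent, both semi-orbits have the same closure as the full orbit. This proves Theorem 1. ∎
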